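\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb}

\begin{document}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newcommand{\qed}{\hbox{\rule[-2pt]{3pt}{6pt}}}
\newenvironment{proof}{{\it Proof.}}{\hfill \qed\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\widetilde{Q}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\fm}{\mathfrak{m}}

\title{Topological Classification of Surface-knots of Large Genus with Finite Symmetric Quandles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify, up to homeomorphism of the $4$-sphere, the surface-knots of large genus whose fundamental symmetric quandle is a given finite one. These include the non-orientable surface-knots with any given finite knot group. Together with the genus, the cobordism class of the tautological coloring is a complete invariant, and all of its values are realized. The main tool is a cancellation theorem for surface-knots with virtually abelian groups. For dihedral quandles we obtain explicit lists and explicit bounds on the genus.
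\end{abstract}

\section{Introduction}

Carter et al. \cite{CJKLS} obtained invariants of oriented surface-links from cocycles of finite quandles. Kamada and Oshiro \cite{KO} extended them to non-orientable surface-links by means of symmetric quandles, and used them to bound triple point numbers. All of these invariants factor through the cobordism class of a colored surface-link; cf. \cite{CKS, FRS, Nosaka}. It is natural to ask how much of a surface-knot this class and the fundamental symmetric quandle determine.

The existing classification theorems for surface-knots other than spheres concern cyclic knot groups, and they are topological. An orientable surface-knot with group $\Z$ and genus at least $3$ is topologically unknotted (Conway and Powell \cite{CP}). So is a non-orientable one with group $\Z/2\Z$ and non-extremal normal Euler number (Conway, Orson and Powell \cite{COP}, following \cite{Lawson, Kreck90}). The latter statement fails smoothly \cite{FKV}, and it fails for some locally flat surfaces of extremal Euler number \cite{CG}. We know of no corresponding classification for a non-cyclic group.

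In this paper we treat every knot group with finite commutator subgroup, that is, every finite fundamental symmetric quandle. We fix such a quandle and a normal Euler number, and show that in each sufficiently large genus the topological types of surface-knots correspond bijectively to the colored cobordism classes, modulo automorphisms of the quandle (Theorem~\ref{thm:main}). In particular their number is finite and independent of the genus. When the good involution is the identity map, the classification holds for all Euler numbers outside a strip of bounded width along the extremal ones. For example, outside such a strip a non-orientable surface-knot with a given dihedral group is determined by its genus and Euler number (Theorem~\ref{thm:dihedral}). Oriented surface-knots of genus at least $13$ with quandle $R_p$ fall into three topological types in each genus, and a single quandle cocycle invariant tells them apart (Theorem~\ref{thm:three}).

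Passing from a colored cobordism to an equivalence after adding unknotted tori is an elementary argument in the manner of \cite{HKaw, BS}, and we claim no novelty for it. The point of the paper is that the tori can be removed. This rests on Theorem~\ref{thm:cancel}, an analogue for knotted surfaces of the cancellation theorems of Hambleton and Kreck \cite{HK}, Crowley and Sixt \cite{CS} and Khan \cite{Khan}. Those theorems require an $S^2\times S^2$ summand. The exterior of a surface in $S^4$ never has one, since its equivariant intersection form takes values in the augmentation ideal. We show that the degenerate summands supplied by unknotted tori can be used instead. The argument is modeled on the general position method of Serre and Bass \cite{Bass}. We also borrow a counting argument from Dunfield and Thurston \cite{DT}. Because of it, the genus bound in Theorem~\ref{thm:main} is not effective. We do not classify surface-knots of small genus.

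This paper is organized as follows. In \S\ref{sec:main} we state the classification theorem. In \S\ref{sec:handles} we collect the facts on $1$-handles and colored cobordisms. In \S\ref{sec:algebra} we study unimodular elements of quadratic modules, and in \S\ref{sec:cancel} we deduce the cancellation theorem. The classification theorem is proved in \S\ref{sec:stable}. Examples and an application to triple point numbers are given in \S\ref{sec:examples}.

\section{Colored surface-links and the classification theorem}\label{sec:main}

A {\it surface-link} is a closed smooth surface in the oriented $4$-sphere, and a {\it surface-knot} is a connected one. We write $h(F)=2-\chi(F)$ for the {\it Euler genus} of a surface-knot and $e(F)$ for its normal Euler number. Whitney's congruence says that $e(F)\equiv 2h(F) \pmod 4$. We denote by $T$ the unknotted torus, and by $P_\pm$ the unknotted projective planes with $e=\pm2$. Two surface-knots are {\it equivalent} (or {\it topologically equivalent}) if an orientation-preserving diffeomorphism (or homeomorphism) of $S^4$ carries one to the other. They are {\it stably equivalent} if they become equivalent after connected sums with copies of $T$.

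A {\it symmetric quandle} $(X,\rho)$ is a quandle $X$ with an involution $\rho$ such that $\rho(x^y)=\rho(x)^y$ and $x^{\rho(y)}=x^{y^{-1}}$. We call it {\it connected} if $\rho$ and the maps $x\mapsto x^y$ generate a transitive group. For a codimension-two submanifold $L$, the {\it fundamental symmetric quandle} $\Q_L$ consists of the homotopy classes of oriented meridian disks joined to a base point, and $\rho$ reverses the disk \cite{KO}. For a surface-link, the associated group of $\Q_L$ is $\pi_1(S^4\setminus L)$; see \cite{Kbook}. For a surface-knot $F$, the quandle $\Q_F$ is connected, and it determines whether $F$ is orientable. We say that $F$ is {\it of type} $(X,\rho)$ if $\Q_F\cong(X,\rho)$.

\begin{lemma}\label{lem:finite}
Let $F$ be a surface-knot with group $G$. Then $\Q_F$ is finite if and only if the commutator subgroup $G'$ is finite. In this case $G$ is finite if $F$ is non-orientable, and virtually infinite cyclic otherwise.
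\end{lemma}

\begin{proof}
An element acting trivially on $\Q_F$ commutes with all meridians. So if $\Q_F$ is finite, the center of $G$ has finite index, and $G'$ is finite by Schur's theorem. Conversely, let $G'$ be finite. A meridian $\mu$ generates $G/G'$, which is $\Z/2\Z$ or $\Z$, so $\langle\mu\rangle$ has finite index. The set $\Q_F$ has at most two $G$-orbits, and the stabilizer of each element contains a meridian.
\end{proof}

\begin{definition}{\rm
A {\it coloring} of $L$ is a homomorphism $c:\Q_L\to(X,\rho)$. Two colored surface-links are {\it cobordant} if there is a smooth cobordism in $S^4\times[0,1]$ between them, missing the base point line, with a coloring that restricts to the given ones. Let $\Omega_e(X,\rho)$ be the set of cobordism classes with normal Euler number $e$. For a surface-knot $F$ of type $(X,\rho)$, we choose an isomorphism $c:\Q_F\to(X,\rho)$ and put
\[
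\omega(F)=[(F,c)]\ \in\ \Omega_{e(F)}(X,\rho)/{\rm Aut}(X,\rho).
\]
The class of the empty link is denoted by $0$.
}\end{definition}

\begin{theorem}\label{thm:main}
Let $(X,\rho)$ be a finite connected symmetric quandle and $e$ an even integer. There is an integer $N$ such that the following hold for every $h\geq N$ with $2h\equiv e\pmod 4$.

{\rm (1)} For surface-knots $F$ and $F'$ of type $(X,\rho)$ with Euler genus $h$ and normal Euler number $e$, the following are equivalent.

\quad{\rm (a)} $F$ and $F'$ are topologically equivalent.

\quad{\rm (b)} $F$ and $F'$ are stably equivalent.

\quad{\rm (c)} $\omega(F)=\omega(F')$.

{\rm (2)} The invariant $\omega$ is a bijection from the set of topological types of such surface-knots onto $\Omega_e(X,\rho)/{\rm Aut}(X,\rho)$, and this set is finite.

Moreover, if $\rho$ is the identity map, then we can take $N=|e|/2+N_0$, where $N_0$ depends only on $X$.
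\end{theorem}

Recall that $h\geq |e|/2$ for every surface-knot \cite{Massey}.

\section{1-handles and colored cobordisms}\label{sec:handles}

A $1$-handle attached to a surface $L$ determines a pair $(x,y)$ of elements of $\Q_L$, up to the simultaneous action of the group and of $\rho$. Namely, join the base point to the middle of the core, and follow the core to meridian disks at its two feet, oriented so that they agree along the tube. We use the following standard facts; see \cite{Boyle, Kcords, Kbook}. They hold in any oriented $4$-manifold, since homotopic arcs are isotopic.

\begin{description}
\item[(H1)] Every pair $(x,y)$ comes from a $1$-handle, and surgery along the handle imposes the relation $x=y$ on $\Q_L$. Hence a coloring $c$ with $c(x)=c(y)$ passes to the surgered surface, and the trace of the surgery is a colored cobordism. We then call the handle {\it compatible} with $c$.
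\item[(H2)] If $L$ is connected and $x=y$, then the surgered surface is equivalent to $L\#T$. Its quandle and its group are naturally those of $L$.
\end{description}

A surface-knot obtained from a trivial link of $2$-spheres by surgery along $1$-handles is called {\it ribbon}. Surgery along a $1$-handle does not increase the triple point number $t$, because the tube can be taken thin and disjoint from the double curves of a diagram.

\begin{lemma}\label{lem:realize}
Let $(X,\rho)$ be finite and connected. There is a ribbon surface-knot $R$ of type $(X,\rho)$, and $\omega(R)=0$. For every colored surface-link $(L,c)$ there is a surface-knot $F$ of type $(X,\rho)$ with $\omega(F)=[(L,c)]$ and $t(F)\leq t(L)$.
\end{lemma}

\begin{proof}
Take a trivial link with one sphere for each element of $X$. Its quandle is free, and it bounds colored $3$-balls. By (H1) we can impose the finitely many defining relations of $(X,\rho)$. The result $R$ is connected because $(X,\rho)$ is.

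Next take the split union of $L$ and $R$. For each member of a finite generating set of $\Q_L$, attach a $1$-handle which identifies it with the element of $\Q_R$ of the same color. The quandle of the result $F$ is a quotient of $\Q_R$, so its coloring is bijective.
\end{proof}

\begin{lemma}\label{lem:topinv}
If $F$ and $F'$ are topologically equivalent, then $\omega(F)=\omega(F')$.
\end{lemma}

\begin{proof}
By uniqueness of normal bundles \cite[\S9.3]{FQ}, we may assume that the homeomorphism is a smooth bundle map on a tubular neighborhood of $F$, and that it fixes the base point. Approximate it on the exterior by a smooth map. We get a smooth map $g:S^4\to S^4$ of degree one, transverse to $F'$, with $g^{-1}(F')=F$, which induces an isomorphism $\Q_F\to\Q_{F'}$. Take a based homotopy from $g$ to the identity that is transverse to $F'$. The preimage of $F'$ is a cobordism from $F$ to $F'$, and the homotopy induces a coloring of it by $\Q_{F'}$.
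\end{proof}

\begin{lemma}\label{lem:stable}
Two surface-knots $F$ and $F'$ of type $(X,\rho)$ are stably equivalent if and only if $\omega(F)=\omega(F')$.
\end{lemma}

\begin{proof}
The only if part follows from (H1) and (H2). Suppose that $(F,c)$ and $(F',c')$ are cobordant, where $c$ and $c'$ are bijective. Isotope the cobordism so that the height is a Morse function with critical points in order of index \cite{BP}. Let $L$ be the colored level surface between indices $1$ and $2$. It is obtained by surgery along compatible $1$-handles from the union of $F$ and spheres $U_1,\dots,U_n$, which bound disjoint balls missing $F$.

Since $c$ is onto, we can join each $U_i$ to $F$ by a compatible $1$-handle $k_i$ that misses the interiors of the balls. By general position the $k_i$ miss the previous handles, so they are also attached to $L$. Surgery on $F\cup U_1\cup\dots\cup U_n$ along the $k_i$ gives back $(F,c)$. Since $c$ is injective, (H2) applies to each of the previous handles in turn. Thus the surgery on $L$ along the $k_i$ gives a sum of $F$ with copies of $T$, and its coloring is bijective.

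From the other end we get handles $k'_j$ on $L$ with the same property for $F'$. By (H2), the surgery on $L$ along both families is stably equivalent to $F$ and to $F'$.
\end{proof}

\begin{remark}\label{rem:cocycle}{\rm
Births, deaths and surgeries along compatible $1$-handles do not affect the colored triple points of a diagram. Hence the homology class and the cocycle evaluations of \cite{CJKLS, KO} are invariant under colored cobordism. By Lemma~\ref{lem:topinv}, the quandle cocycle invariants are invariants of the topological type.
}\end{remark}

\section{Unimodular elements of quadratic modules}\label{sec:algebra}

Let $G$ be a group generated by $\mu_1,\dots,\mu_m$, with a normal subgroup $\Z^{d-1}$ of finite index. Put $\Lambda=\Z[G]$, with the involution $\bar g=g^{-1}$. Let $I$ be the augmentation ideal and $\xi_i=1-\mu_i$, so that $I=\sum\xi_i\Lambda$. Let $R\subset\Z[\Z^{d-1}]$ be the subring of elements invariant under conjugation by $G$ and under the involution. It is a noetherian domain of Krull dimension $d$, it is central in $\Lambda$, and $\Lambda$ is a finitely generated $R$-module.

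A {\it quadratic module} is a left $\Lambda$-module with a hermitian form $\lambda$, linear in the first variable, and a quadratic refinement $q$ with values in $\Lambda/\{s-\bar s\}$. The form may be singular, and the module need not be projective. A {\it hyperbolic pair} consists of $\be,\bff$ with $\lambda(\be,\bff)=1$ and $q(\be)=q(\bff)=0$. An element $x$ of a quadratic module $V$ is {\it unimodular} if the right ideal $\lambda(x,V)$ is $\Lambda$.

\begin{definition}{\rm
A {\it block} is the quadratic module with basis $u_1,v_1,\dots,u_m,v_m$ such that $\lambda(u_i,v_j)=\delta_{ij}\xi_i$, and such that $\lambda$ and $q$ vanish on the span of the $u_i$ and on the span of the $v_i$.
}\end{definition}

Let $V=H\perp M$, where $H$ is spanned by a hyperbolic pair $\be,\bff$. Write an element as $x=a\be+b\bff+z$ with $z\in M$. For $w\in M$ and $c\in\Lambda$ representing $q(w)$, we have the usual transvection
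\[
E(w,c):\ (a,b,z)\longmapsto (a+\lambda(z,w)-bc,\ b,\ z-bw).
\]
For $u$ in the span of the $u_i$ of a block which is an orthogonal summand of $M$, we have the transvection
\[
F(u):\ (a,b,z)\longmapsto (a,\ b+\lambda(z,u),\ z-au).
\]
These are isometries, the first fixing $\be$ and the second fixing $\bff$. We call them {\it moves}. We say that $x$ is {\it reduced} if
\[
a-1\in I,\qquad b\in I,\qquad \lambda(z,M)\subset I.
\]
Moves preserve this condition. If $B$ is a block in $M$ and $\alpha_i$ is the coefficient of $u_i$ in $x$, we put
\[
J_B=\lambda\Big(x,\sum\Lambda v_i\Big)=\sum\alpha_i\xi_i\Lambda .
\]

\begin{proposition}\label{prop:algebra}
Suppose that $M$ is the orthogonal sum of $2d+2$ blocks and any other quadratic module. Then every reduced unimodular element of $V$ is carried by moves to an element with $a=1$.
\end{proposition}

We prepare three lemmas. In what follows $x$, $a$, $b$, $z$, $\alpha_i$ and $J_B$ always refer to the current element.

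\begin{lemma}\label{lem:semisimple}
Let $A$ be a semisimple ring, $K$ a right ideal, and $\theta:P\to A$ a homomorphism from a finitely generated right module. If $P$ has a quotient isomorphic to $\theta(P)+K$, then there is $\delta:P\to K$ with $(\theta+\delta)(P)=\theta(P)+K$.
\end{lemma}

\begin{proof}
Write $P=P_1\oplus\theta^{-1}(K)$. Then $\theta(P)+K\cong P_1\oplus K$. Comparing multiplicities of simple modules, we find a surjection $\pi:\theta^{-1}(K)\to K$. Put $\delta=0$ on $P_1$ and $\delta=\pi-\theta$ on $\theta^{-1}(K)$.
\end{proof}

For a finite set $S$ of maximal ideals of $R$, let $\fm_S$ be their intersection, and let $A_S$ be the quotient of $\Lambda/\fm_S\Lambda$ by its Jacobson radical. This ring is semisimple. A move is {\it trivial modulo} $S$ if $w$ or $u$ lies in $\fm_SM$ and $c\in\fm_S\Lambda$. Such a move changes $x$ by an element of $\fm_SV$.

\begin{lemma}\label{lem:local}
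Let $x$ be reduced and unimodular, and let $M=M'\perp M''$, where $M'$ has a block $B$ as an orthogonal summand. Let $S$ and $S'$ be disjoint finite sets of maximal ideals of $R$. By moves $E(w,c)$ with $w\in M'$, trivial modulo $S'$, we can arrange that
\[
a\Lambda+\lambda(x,M'')+\fm_S\Lambda=\Lambda .
\]
\end{lemma}

\begin{proof}
We compute in $A=A_S$ and lift elements of $A$ to $\Lambda$ when needed. Choose $n\in\fm_{S'}$ with $n\equiv1$ modulo $\fm_S$. Replacing $(w,c)$ by $(nw,n^2c)$ makes a move trivial modulo $S'$ without altering the computation in $A$. So we may ignore $S'$.

Let $\mathfrak{a}$ be the image in $A$ of $\lambda(x,H\perp M')=a\Lambda+b\Lambda+\lambda(z,M')$. The moves preserve $\mathfrak a$ and the $M''$-component of $x$. Since $x$ is unimodular, it suffices by Nakayama's lemma to arrange that $aA=\mathfrak a$.

First let $P=\bigoplus\xi_iA$ and $\theta(p_1,\dots,p_m)=\sum\alpha_ip_i$, using the coefficients in $B$. The module $P$ maps onto $IA$, which contains $\theta(P)+bA$. So Lemma~\ref{lem:semisimple} applies with $K=bA$. The resulting $\delta$ has the form $(p_i)\mapsto-\sum bt_ip_i$. The move $E(\sum t_iu_i,0)$ replaces $\alpha_i$ by $\alpha_i-bt_i$, and afterwards $bA\subset J_BA$.

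Secondly, apply Lemma~\ref{lem:semisimple} to left multiplication by $a$ on $P=A$, with $K=J_BA$. We get $v\in\sum\Lambda v_i$ with $(a+\lambda(z,v))A=aA+J_BA$. After the move $E(v,0)$ we have $bA\subset aA$.

Finally, let $\eta$ be an idempotent which generates the right annihilator of $a$ in $A$. Then $\eta A\cong A/aA$, so $\eta A$ maps onto $\mathfrak a/aA$. The image of $\lambda(z,M')$ also maps onto $\mathfrak a/aA$, and $\eta A$ is projective. Hence there is $w\in M'$ such that $j=\lambda(z,w)$ satisfies $j\eta A+aA=\mathfrak a$. Let $c$ represent $q(w)$. The move $E(\bar\eta w,\bar\eta c\eta)$ replaces $a$ by
\[
a'=a+(j-b\bar\eta c)\eta .
\]
Since $a'(1-\eta)=a$, we have $bA\subset aA\subset a'A$. Since $a'\eta=j\eta-b\bar\eta c\eta$, we also have $j\eta\in a'A$. Thus $a'A=\mathfrak a$.
\end{proof}

\begin{lemma}\label{lem:free}
Let $x$ be reduced and unimodular, and suppose that $M$ has an orthogonal summand $C\perp B_1\perp\dots\perp B_{d+1}$ consisting of blocks. Let $S'$ be a non-empty finite set of maximal ideals of $R$. By moves we can arrange that

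{\rm (1)} $J_C+\fm I=I$ for every $\fm\in S'$, and

{\rm (2)} the component of $x$ in the orthogonal summand complementary to $C$ is unimodular.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:local} with $M''=0$, we make $a$ invertible modulo $\fm_{S'}\Lambda$. The move $F(\sum t_iu_i)$ replaces $\alpha_i$ by $\alpha_i-at_i$. So we can make $\alpha_i\equiv1$ modulo $\fm_{S'}\Lambda$ for all $i$, both in $C$ and in $B_1$. This gives (1). All later moves will be trivial modulo $S'$, so (1) will persist.

Put $K_j=\lambda(x,B_1\perp\dots\perp B_j)\subset I$, and let $Z_j\subset{\rm Spec}\,R$ be the support of $I/K_j$. It is closed. By Nakayama's lemma $Z_1$ misses $S'$, so $\dim Z_1\leq d-1$.

Suppose that $j\leq d$, that $Z_j$ misses $S'$, and that $\dim Z_j\leq d-j$. Let $S$ consist of a closed point from each irreducible component of $Z_j$. Apply Lemma~\ref{lem:local} with $M''=B_1\perp\dots\perp B_j$. It leaves $K_j$ unchanged and gives $a\Lambda+K_j+\fm_S\Lambda=\Lambda$. By a move $F(u)$ with $u\in B_{j+1}$, trivial modulo $S'$, we then make $\alpha_i\equiv1$ modulo $K_j+\fm_S\Lambda$ for all $i$ in $B_{j+1}$. Now $K_{j+1}+\fm_SI$ contains every $\xi_i$, so it equals $I$. Therefore $Z_{j+1}\subset Z_j\setminus S$, and $\dim Z_{j+1}\leq d-j-1$.

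By induction $Z_{d+1}$ is empty, that is, $K_{d+1}=I$. Since $a-1\in I$, we have $a\Lambda+K_{d+1}=\Lambda$, which gives (2).
\end{proof}

{\it Proof of Proposition~{\rm\ref{prop:algebra}}.}
Name the blocks $C_1,\dots,C_{d+1},B_1,\dots,B_{d+1}$, and put $L_j=J_{C_1}+\dots+J_{C_j}$. We arrange by induction on $j$ that the support of $I/L_j$ has dimension at most $d-j$, and that the component $x_j$ of $x$ in the summand complementary to $C_1\perp\dots\perp C_j$ is unimodular.

For $j=0$ there is nothing to do. Given the assertion for some $j\leq d$, choose a non-empty finite set $S'$ of closed points meeting every irreducible component of that support. Apply Lemma~\ref{lem:free} to $x_j$, which is reduced, with $C=C_{j+1}$. The moves do not change $L_j$. The support of $I/L_{j+1}$ lies in that of $I/L_j$ and misses $S'$. This gives the assertion for $j+1$.

We end with $L_{d+1}=I$. Hence $1-a=\lambda(z,v)$ for some $v$ in the span of the elements $v_i$ of $C_1,\dots,C_{d+1}$. Since $q(v)=0$, the move $E(v,0)$ is defined, and it makes $a=1$.
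\hfill\qed

\section{A cancellation theorem for surface-knots}\label{sec:cancel}

Let $W$ and $W'$ be closed oriented $4$-manifolds containing surfaces $F$ and $F'$. We say that $(W,F)$ and $(W',F')$ are {\it externally equivalent} if they become diffeomorphic as pairs, preserving the ambient orientations, after connected sums with copies of $S^2\times S^2$ away from the surfaces.

\begin{theorem}\label{thm:cancel}
Let $F_0$ be a surface-knot whose group $G$ is generated by $m$ meridians and contains $\Z^{d-1}$ as a subgroup of finite index. Put $F_1=F_0\#rT$, where $r\geq(2d+2)m$. If a surface-knot $F$ is externally equivalent to $F_1$, then $F$ is topologically equivalent to $F_1$. The homeomorphism can be chosen to agree on $F$ with the given external equivalence.
\end{theorem}

No hypothesis on summands of $F$ is made. In the proof we use the following results. Virtually abelian groups are good in the sense of \cite{FQ}. Let $Z$ be a compact connected spin $4$-manifold with good fundamental group. Its second homotopy group is a quadratic module, where $q$ counts the self-intersections of immersions with trivial normal bundle.

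\begin{description}
\item[(T1)] Every hyperbolic pair in $\pi_2(Z)$ is represented by the two factors in a topological splitting $Z=Z'\#(S^2\times S^2)$; see \cite{FQ} and \cite[Corollary 1.4]{PRT}. We call $Z'$ a {\it complement} of the pair.
\item[(T2)] A compact $5$-dimensional $s$-cobordism with good fundamental group, which is a product over the boundary, is a topological product relative to the boundary \cite[Theorem 7.1A]{FQ}.
\end{description}

\begin{lemma}\label{lem:pairs}
Let $(\be,\bff)$ and $(\be',\bff')$ be hyperbolic pairs in $\pi_2(Z)$ with $\lambda(\be',\bff)=1$. Then their complements are homeomorphic relative to the boundary.
\end{lemma}

\begin{proof}
Attach $3$-handles to $Z\times[0,1]$ along the sphere $\bff$ at level $0$ and along the sphere $\be'$ at level $1$. The result is a cobordism between the two complements, and both ends induce isomorphisms on $\pi_1$. Relative to the lower end it has one $2$-handle and one $3$-handle, with incidence number $\lambda(\be',\bff)=1$. So it is an $s$-cobordism, and (T2) applies.
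\end{proof}

{\it Proof of Theorem~{\rm\ref{thm:cancel}}.}
Let $E$, $E_0$ and $E_1$ be the exteriors of $F$, $F_0$ and $F_1$. The exterior of $T$ is homotopy equivalent to $S^1\vee S^2\vee S^2$, where $S^1$ is a meridian $\mu$. Its second homotopy group has a basis $u,v$ with $q(u)=q(v)=0$ and $\lambda(u,v)=1-\mu$; see \cite{CP}. The exterior of a connected sum is the union of the two exteriors along a meridional solid torus. Hence $\pi_2(E_1)$ is the orthogonal sum of $\pi_2(E_0)$ and $r$ free modules $\Lambda u\oplus\Lambda v$ of this form. Replacing $u,v$ by $gu,gv$ replaces $\mu$ by $g\mu g^{-1}$. After inverting some of the $m$ generators if necessary, they are all conjugates of $\mu$. Therefore $\pi_2(E_1)$ has $2d+2$ blocks as an orthogonal summand.

By hypothesis there are $k\geq0$ and an orientation-preserving homeomorphism
\[
\Phi:\ E\,\#\,k(S^2\times S^2)\longrightarrow Z=E_1\,\#\,k(S^2\times S^2)
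\]
which is a map of circle bundles on the boundary. The two numbers of summands agree by the Euler characteristic. We show that if $k>0$, then $k$ can be lowered by one without changing the map on the boundary.

Let $(\be,\bff)$ be the hyperbolic pair of the last summand of $Z$, and write $\pi_2(Z)=H\perp M$ accordingly. Let $(x,x')$ be the image under $\Phi$ of the pair of the last summand of the source. The integral intersection form of $E_1\subset S^4$ vanishes. So the component of $x$ in $H_2(\#k(S^2\times S^2))$ is primitive and has square zero. The isometries of this even unimodular lattice are transitive on such vectors, and they are induced by diffeomorphisms \cite{Wall}, which may be taken to fix a ball. After composing $\Phi$ with one of them, $x$ and $\be$ have the same integral intersection number with every class. This says that $x$ is reduced. It is unimodular because $\lambda(x,x')=1$.

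By Proposition~\ref{prop:algebra} there are moves $\sigma_1,\dots,\sigma_n$ with $\lambda(\sigma_n\cdots\sigma_1x,\bff)=1$. Put $g_i=\sigma_1^{-1}\cdots\sigma_i^{-1}$ and $g_0=1$. Each $\sigma_i$ fixes $\be$ or $\bff$, so the hyperbolic pairs $(g_{i-1}\be,g_{i-1}\bff)$ and $(g_i\be,g_i\bff)$ have a member in common. Also $\lambda(x,g_n\bff)=1$. By (T1) and Lemma~\ref{lem:pairs}, the complements of all these pairs and of $(x,x')$ are homeomorphic relative to the boundary. Those of $(\be,\bff)$ and $(x,x')$ are $E_1\#(k-1)(S^2\times S^2)$ and $E\#(k-1)(S^2\times S^2)$.

By induction we obtain a homeomorphism $E\to E_1$ which is the given bundle map on the boundary. It extends over the tubular neighborhoods.
\hfill\qed

\section{External equivalence classes in large genus}\label{sec:stable}

Fix a finite connected symmetric quandle $(X,\rho)$ with associated group $G$. Consider pairs $(W,F)$ such that $W$ is a closed simply connected smooth spin $4$-manifold of signature zero, and $F$ is a closed connected surface in $W$ with $\pi_1(W\setminus F)\cong G$ and $\Q_F\cong(X,\rho)$. Let ${\cal E}(h,e)$ be the set of external equivalence classes of such pairs with Euler genus $h$ and normal Euler number $e$. Let ${\cal S}(h,e)\subset{\cal E}(h,e)$ consist of the classes which have a representative with $W=S^4$. Connected sum with $T$ defines a map
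\[
s:\ {\cal E}(h,e)\longrightarrow{\cal E}(h+2,e),
\]
which sends ${\cal S}(h,e)$ into ${\cal S}(h+2,e)$. We use the following theorem of Kreck \cite[Theorem 2 and Corollary 3]{Kreck99}.

\begin{description}
\item[(K)] Let $E$ and $E'$ be compact connected smooth spin $4$-manifolds with maps to $BG$ inducing isomorphisms on $\pi_1$. Let $\phi:\partial E\to\partial E'$ be a diffeomorphism compatible with the spin structures and the maps. If $E\cup_\phi-E'$ is zero in $\Omega_4^{\rm Spin}(BG)$, then $\phi$ extends to a diffeomorphism after connected sums with copies of $S^2\times S^2$.
\end{description}

\begin{lemma}\label{lem:Efinite}
The set ${\cal E}(h,e)$ is finite.
\end{lemma}

\begin{proof}
The boundary of the exterior $E$ of $F$ is a circle bundle $Y$, which is determined by $h$, $e$ and the orientability of $F$. It carries one of finitely many spin structures. If $G$ is finite, there are finitely many homomorphisms $\pi_1(Y)\to G$. If $G$ is infinite, then $F$ is orientable and the meridian generates $H_1(E)\cong\Z$. In this case $e=0$, and we can identify $Y$ with $F\times S^1$ so that $\pi_1(F)$ maps into the finite group $G'$. Again there are finitely many possible homomorphisms.

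So it suffices to consider exteriors with a fixed spin boundary $Y\to BG$. Each has signature zero by Novikov additivity. Fix one of them, $E_*$. The class of $E\cup-E_*$ lies in the kernel of the signature on $\Omega_4^{\rm Spin}(BG)$. This kernel is finite by the Atiyah--Hirzebruch spectral sequence, since $H_2(G;\Z/2\Z)$, $H_3(G;\Z/2\Z)$ and $H_4(G;\Z)$ are finite. If $E$ and $E'$ give the same class, then $E\cup-E'$ is null-bordant, and the two pairs are externally equivalent by (K).
\end{proof}

\begin{lemma}\label{lem:onto}
If $h\geq4|G'|^2$, then $s:{\cal E}(h,e)\to{\cal E}(h+2,e)$ is surjective.
\end{lemma}

\begin{proof}
Let $(W,F)$ represent an element of ${\cal E}(h+2,e)$. Let $P\subset G$ be the peripheral subgroup and $\mu$ the meridian. The subgroup $\langle\mu\rangle$ is normal in $P$, and $n=|P/\langle\mu\rangle|$ is at most $|G'|$. We have a homomorphism $\psi:\pi_1(F)\to P/\langle\mu\rangle$.

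We first find handles on which $\psi$ is trivial, as in \cite{DT}. An orientable subsurface of genus $n$ contains non-separating simple loops $\gamma_1,\dots,\gamma_n$, one in each handle, such that each product $\gamma_i\gamma_{i+1}\cdots\gamma_j$ is represented by a non-separating simple loop. By the pigeonhole principle one of these products lies in $\ker\psi$. Hence an orientable subsurface of genus $n^2$ contains $n$ disjoint one-holed tori with dual curves $\gamma_i,\delta_i$ such that $\psi(\gamma_i)=1$. In the same way some product $\delta_i\cdots\delta_j$ lies in $\ker\psi$, and it is represented by a simple loop meeting $\gamma_i$ once. This gives a one-holed torus on which $\psi$ is trivial. Since $F$ contains an orientable subsurface of genus $2n^2$, it contains a one-holed surface $\Sigma$ of genus two on which $\psi$ is trivial.

Choose a unit normal vector field $\nu$ on $\Sigma$. The push-off along $\nu$ gives a homomorphism $\pi_1(\Sigma)\to\langle\mu\rangle$. After twisting $\nu$ by an element of $H^1(\Sigma;\Z)$, this homomorphism is trivial. The normal framing $(\nu,\nu^\perp)$ induces a spin structure on $\Sigma$. Its quadratic form on $H_1(\Sigma;\Z/2\Z)$ vanishes on some non-zero class. So there is a non-separating simple closed curve $\gamma\subset\Sigma$ whose induced spin structure bounds. Let $\delta\subset\Sigma$ be a simple closed curve meeting $\gamma$ transversely once.

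Let $\gamma'$ be the push-off of $\gamma$ along $\nu$. Frame it by $(\tau,\nu,\nu^\perp)$, where $\tau$ is the normal of $\gamma$ in $\Sigma$, and perform surgery on it within a tubular neighborhood of $F$. The spin structure extends over this surgery, and $\gamma'$ is null-homotopic in $W\setminus F$. Hence the result is $(W',F)=(W,F)\#(S^2\times S^2)$. The annulus from $\gamma$ to $\gamma'$ extends in $W'$ to a disk $D$, with interior disjoint from $F$, over which $\tau$ extends as a non-vanishing normal field. Compress $F$ along $D$, and call the resulting connected surface $F_0$.

The surface $F$ is obtained from $F_0$ by surgery along a $1$-handle over which $\delta$ runs once. The push-off of $\delta$ along $-\nu$ can be moved radially out of the tubular neighborhood without meeting $D$, and it is null-homotopic outside that neighborhood. Since $\delta$ is two-sided in $F$, this shows that the two elements of $\Q_{F_0}$ determined by the handle are equal. By (H2) we have $F=F_0\#T$, and $(W',F_0)$ represents an element of ${\cal E}(h,e)$.
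\end{proof}

\begin{proposition}\label{prop:stability}
For each even $e$ there is $N_1$ such that $s:{\cal S}(h,e)\to{\cal S}(h+2,e)$ is bijective for all $h\geq N_1$ with $2h\equiv e\pmod4$. If $\rho={\rm id}$, then we can take $N_1-|e|/2$ to be independent of $e$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:Efinite} and \ref{lem:onto}, the maps $s$ on the sets ${\cal E}(h,e)$ are eventually surjections of finite sets, so they are eventually bijections. Under these bijections the sets ${\cal S}(h,e)$ form an increasing sequence of subsets of a finite set. This proves the first assertion.

Let $\rho={\rm id}$. Then the meridians are involutions, and connected sum with $P_\pm$ changes neither the group nor the quandle. Write ${\cal E}_{i,j}={\cal E}(i+j,2i-2j)$, and define ${\cal S}_{i,j}$ likewise. We have maps $p_+:{\cal E}_{i,j}\to{\cal E}_{i+1,j}$ and $p_-:{\cal E}_{i,j}\to{\cal E}_{i,j+1}$. The sum with $P_+\#P_-$ is the surgery along a local $1$-handle with pair $(x,\rho(x))$. Since $\rho(x)=x$, (H2) gives $s=p_+p_-=p_-p_+$.

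By Lemma~\ref{lem:onto}, the maps $p_\pm$ are surjective when $i$ and $j$ are large. On this quadrant $|{\cal E}_{i,j}|$ is non-increasing in each variable. Starting from a point where it is least, we obtain a smaller quadrant on which the $p_\pm$ are bijective. There $|{\cal S}_{i,j}|$ is bounded and non-decreasing in each variable, so it is constant on a still smaller quadrant. Finally, $\min\{i,j\}=(h-|e|/2)/2$.
\end{proof}

{\it Proof of Theorem~{\rm\ref{thm:main}}.}
By Lemma~\ref{lem:finite}, Theorem~\ref{thm:cancel} applies to surface-knots of type $(X,\rho)$, with $d\leq2$ and $m=|X|$. Put $r=6|X|$ and $N=N_1+2r$, and let $h\geq N$.

By Proposition~\ref{prop:stability}, each class in ${\cal S}(h,e)$ has a representative $F_0\#rT$ in $S^4$. By Theorem~\ref{thm:cancel}, every surface-knot in the class is topologically equivalent to this representative. So in this range externally equivalent surface-knots are topologically equivalent.

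(1) Lemma~\ref{lem:topinv} gives (a) $\Rightarrow$ (c), and Lemma~\ref{lem:stable} gives (c) $\Rightarrow$ (b). Assume (b). Then the classes of $F$ and $F'$ have the same image under some power of $s$. By Proposition~\ref{prop:stability} the classes are equal, and (a) follows.

(2) The map $\omega$ is injective by (1), and its domain is finite by Lemma~\ref{lem:Efinite}. By Lemma~\ref{lem:realize}, any element of $\Omega_e(X,\rho)/{\rm Aut}(X,\rho)$ is $\omega(F')$ for some surface-knot $F'$. After adding tori we may assume that $h(F')=h+2k$ with $k\geq0$. By Proposition~\ref{prop:stability}, $F'$ is externally equivalent to $F\#kT$ for some surface-knot $F$ with $h(F)=h$. Hence these two are topologically equivalent, and $\omega(F)=\omega(F\#kT)=\omega(F')$.

The last assertion follows from that of Proposition~\ref{prop:stability}.
\hfill\qed

\section{Examples and applications}\label{sec:examples}

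We begin with consequences of Theorem~\ref{thm:main} which hold for all finite symmetric quandles.

\begin{corollary}\label{cor:triple}
Fix a finite connected symmetric quandle $(X,\rho)$ and an even integer $e$. Let $F$ be a surface-knot of type $(X,\rho)$ with $e(F)=e$ and sufficiently large Euler genus.

{\rm (1)} $F$ is topologically equivalent to $F_0\#T$ for some surface-knot $F_0$. If $\rho={\rm id}$, then it also has topological summands $P_+$ and $P_-$.

{\rm (2)} $F$ is topologically equivalent to a ribbon surface-knot if and only if $\omega(F)=0$.

{\rm (3)} The least triple point number of a surface-knot topologically equivalent to $F$ equals the least triple point number of a colored surface-link representing $\omega(F)$. In particular, it is bounded in terms of $(X,\rho)$ and $e$.
\end{corollary}

\begin{proof}
Assertion (1) was shown in \S\ref{sec:stable}. The only if part of (2) and one inequality in (3) follow from (H1) and Lemma~\ref{lem:topinv}. For the rest, choose for each of the finitely many values of $\omega$ a colored surface-link of least triple point number. Replace it by a surface-knot $F'$ as in Lemma~\ref{lem:realize}, taking $F'$ to be ribbon when the value is $0$. If $h(F)$ is at least $N$ and at least every $h(F')$, then $F$ is topologically equivalent to one of the surface-knots $F'\#kT$.
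\end{proof}

In contrast to (1), a knotted projective plane need not have an unknotted one as a topological summand \cite{HKMN}.

For the dihedral quandles the counting argument is not needed, and the bounds are explicit. Let $K_{n,k}$ be the $2$-twist spin of the $2$-bridge knot $S(n,k)$, where $n>1$ is odd. It is fibered by the punctured lens space $L(n,k)$ \cite{Zeeman}. Its group is $G_n=\Z/n\Z\rtimes\langle\mu\rangle$, where $\mu$ has infinite order and acts by $-1$.

\begin{theorem}\label{thm:dihedral}
Let $n>1$ be odd, and let $F$ be a non-orientable surface-knot whose group is the dihedral group $D_n$ of order $2n$. If $h(F)\geq|e(F)|/2+18$, then $F$ is topologically equivalent to $K_{n,1}\#iP_+\#jP_-$, where $i+j=h(F)$ and $2(i-j)=e(F)$.
\end{theorem}

\begin{proof}
Let $F'$ be the stated connected sum. Its group is $D_n$, and $i,j\geq9$. As in the proof of Proposition~\ref{prop:stability}, we have $F'=F_0\#8T$. By Theorem~\ref{thm:cancel} with $d=1$ and $m=2$, it suffices to show that $F$ and $F'$ are externally equivalent.

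A meridian is a reflection, and the subgroup it generates is its own normalizer. So the peripheral subgroup has order two. Thus the map $\partial E\to BD_n$ is given by a class $w\in H^1(\partial E;\Z/2\Z)$ which is non-zero on the fiber. Let $\mathfrak s$ be the spin structure induced from $S^4$. The structure $\mathfrak s+w$ does not extend across $F$, and it induces a ${\rm Pin}^-$ structure on $F$. This construction is equivariant for the action of $H^1(F;\Z/2\Z)$, and the Brown invariant of the result is determined by $e(F)$ \cite[\S6]{KT}. The same applies to $F'$.

A ${\rm Pin}^-$ surface is determined by the underlying surface and its Brown invariant; cf. \cite{Pinkall}. Hence there is a diffeomorphism $F\to F'$ preserving these structures. Since $e(F)=e(F')$, it is covered by an orientation-preserving bundle map $\phi:\partial E\to\partial E'$. The homotopy classes of rotations of the fibers form the twisted cohomology group $H^1(F;\Z^{w_1})\cong H_1(F;\Z)$, which maps onto $H^1(F;\Z/2\Z)$. So we can adjust $\phi$ to preserve $w$. Then $\phi^*\mathfrak s'$ and $\mathfrak s$ differ by an element of $H^1(F;\Z/2\Z)$, which is zero by equivariance.

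The map $B(\Z/2\Z)\to BD_n$ is a $2$-local homology equivalence, and $H_4(D_n;\Z)=0$. Also $\widetilde\Omega_4^{\rm Spin}(B(\Z/2\Z))\cong\Omega_3^{{\rm Pin}^-}=0$ \cite{KT}. Hence the signature is injective on $\Omega_4^{\rm Spin}(BD_n)$. Since $E\cup_\phi-E'$ has signature zero, (K) applies.
\end{proof}

Now let $p$ be an odd prime, and consider oriented surface-knots, with equivalences preserving their orientations. Such a surface-knot has group $G_p$ if and only if its fundamental quandle is the dihedral quandle $R_p$. Let $R$ be the ribbon torus obtained from the spun $(2,p)$-torus knot by surgery along a $1$-handle which makes the square of a meridian commute with the other generator. Its group is $G_p$.

\begin{theorem}\label{thm:three}
Let $g\geq13$, and let $k$ be a quadratic non-residue modulo $p$. An oriented surface-knot of genus $g$ with group $G_p$ is topologically equivalent to exactly one of
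\[
R\,\#\,(g-1)T,\qquad K_{p,1}\,\#\,gT,\qquad K_{p,k}\,\#\,gT .
\]
The cocycle invariant associated with Mochizuki's $3$-cocycle of $R_p$ is a complete topological invariant of these surface-knots.
\end{theorem}

\begin{proof}
Identify the group with $G_p$ so that the positive meridian is $\mu$. The centralizer of $\mu$ is $\langle\mu\rangle$, so this is the peripheral subgroup. The relative fundamental class of the exterior defines
\[
\kappa(F)\in H_4(G_p,\langle\mu\rangle)\cong H_4(G_p)\cong H_3(\Z/p\Z)\cong\Z/p\Z .
\]
The middle isomorphism comes from the Wang sequence, and it sends $\kappa(F)$ to the class of a Seifert hypersurface. Changing the identification by a unit $u$ of $\Z/p\Z$ multiplies $\kappa(F)$ by $u^2$. So the class of $\kappa(F)$ modulo non-zero squares is a topological invariant with three possible values. It is unchanged by the sum with $T$. It is zero for $R$, which bounds a hypersurface with free fundamental group. For $K_{p,1}$ and $K_{p,k}$ it is given by the fundamental classes of $L(p,1)$ and $L(p,k)$, which are non-zero and differ by a non-square. Thus the three listed surface-knots have the three different values.

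Let $F'$ be the one with the same value as $F$, and choose identifications with $\kappa(F)=\kappa(F')$. Use the Seifert framings to write $\partial E=F\times S^1$ and $\partial E'=F'\times S^1$. The spin structures on $F$ and $F'$ both bound, so an orientation-preserving diffeomorphism $F\to F'$ matches them. Its product with the identity is compatible with the spin structures and the maps to $BG_p$. Since $H_2(G_p;\Z/2\Z)=H_3(G_p;\Z/2\Z)=0$, an element of $\Omega_4^{\rm Spin}(BG_p)$ is determined by its signature and its image in $H_4(G_p)$. Both vanish for $E\cup-E'$. By (K), $F$ and $F'$ are externally equivalent. Theorem~\ref{thm:cancel} applies with $d=m=2$ and $r=12$.

By Iwakiri's calculation \cite{Iwakiri}, the cocycle invariant of $K_{p,l}$ consists of $p$ copies of the multi-set $\{cli^2\mid i\in\Z/p\Z\}$, for a constant $c\neq0$. That of $R$ consists of zeros. So it takes three different values on the list, and the last assertion follows from Remark~\ref{rem:cocycle}.
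\end{proof}

\end{document}
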